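\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmL}{Theorem}
\renewcommand{\thethmL}{\Alph{thmL}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Tb}{\mathbb T}
\newcommand{\ib}{\mathbf 1}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Inhomogeneous approximation with a fixed target]{Inhomogeneous approximation with a fixed target: transfer operators and Hausdorff dimensions}
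\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set of real numbers $x$ such that $\liminf |q|\,\|qx-y\|>\eps$, for a fixed target $y$, by means of transfer operators attached to a two-sided version of the Ostrowski map. We prove that, for every $0<\eps<1/4$, its Hausdorff dimension is the same for all irrational $y$. The common value exceeds $1/2$ and is given by a Bowen--Ruelle type formula. The corresponding set of pairs $(x,y)$ has dimension one more, and every non-vertical line that is not defined over $\Qb$ cuts it in exactly the common dimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the inhomogeneous approximation constant
\[ M(x,y)=\liminf_{|q|\to\infty}|q|\,\|qx-y\| , \]
where $q$ runs over the integers and $\|\cdot\|$ is the distance to the nearest integer. For $y=0$ this constant is governed by the Gauss map. For general $y$ the same role is played by the Ostrowski skew-product $(x,y)\mapsto(\{1/x\},\{y/x\})$, introduced by Ito \cite{Ito}.

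Berth\'e and Lee \cite{BL} began a transfer operator study of this map, with a view to the dimension of sets of badly approximable pairs. They obtained upper and lower bounds for the dimension of a model set defined by digit restrictions. Here we determine the dimension of the Diophantine sets themselves, and we do so for each irrational target $y$ separately. The answer turns out not to depend on $y$.

\subsection{Homogeneous and inhomogeneous badly approximable numbers}
For $\eps>0$ and $y\in\Rb$, set
\[ \Bad_y(\eps)=\{x\in(0,1): M(x,y)>\eps\},\qquad \Bad(\eps)=\{(x,y)\in(0,1)\times\Rb: M(x,y)>\eps\}. \]
By Minkowski's theorem, $M(x,y)\le 1/4$ if $x$ is irrational and $y\notin\Zb x+\Zb$. For irrational $y$ the relevant range is thus $0<\eps<1/4$.

The homogeneous case is well understood. Hensley \cite{Hen} obtained precise asymptotics for the dimension of sets with bounded partial quotients, and Moreira \cite{Mor} described the dimension of the sublevel sets of the Lagrange constant.

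Much less is known when $y$ is irrational. Kleinbock \cite{Kle} proved that $\bigcup_\eps\Bad(\eps)$ has full dimension, and Einsiedler--Tseng \cite{ET} proved the same for $\bigcup_\eps\Bad_y(\eps)$, for every $y$. For fixed $\eps$, Kim--Kim--Lim \cite{KKL} gave effective upper bounds, smaller than $1$, for $\dim_H\Bad_y(\eps)$. To our knowledge this dimension had not been determined for any irrational $y$. When $x$ is fixed instead, the dimension of the set of admissible targets depends strongly on $x$; see Lim--de Saxc\'e--Shapira \cite{LSS} and Bugeaud--Kim--Lim--Rams \cite{BKLR}.

The sets $\Bad_y(\eps)$ are the horizontal slices of a non-conformal planar fractal. Dimension formulas for such fractals have progressed a great deal, see for instance Li--Pan--Tong--Xu \cite{LPTX}, but they do not give the size of a prescribed slice. Upper bounds for all irrational slices were obtained by Shmerkin \cite{Shm} and Wu \cite{Wu} for products of sets invariant under multiplicatively independent integers. Lower bounds for all slices are usually obtained after a perturbation of the system, as in Moreira--Yoccoz \cite{MY}. No perturbation is available in the present arithmetic setting.

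\subsection{Set up and main results}\label{sub:setup}
Let $|\cdot|$ be the sup norm on $\Rb^2$, and let $\|\cdot\|$ also denote the distance to $0$ in $\Tb^2=\Rb^2/\Zb^2$. A \emph{word} is a finite, possibly empty, sequence $w=a_1\cdots a_n$ of positive integers. With $p_j/q_j=[0;a_1,\dots,a_j]$, we put
\[ T_a=\begin{bmatrix}a&1\\1&0\end{bmatrix},\qquad T_w=T_{a_n}\cdots T_{a_1}=\begin{bmatrix}q_n&p_n\\q_{n-1}&p_{n-1}\end{bmatrix},\qquad q(w)=q_n . \]
These matrices act on $\Tb^2$. For $\alpha,\beta\in[0,1]$, $Z=(X,Y)\in\Rb^2$ and $v\in\Tb^2$, define
\[ f(\alpha,\beta,Z)=\frac{|X+\alpha Y|\,|\beta X-Y|}{1+\alpha\beta},\qquad m(\alpha,\beta,v)=\min_{Z\in v+\Zb^2}\big(f(\alpha,\beta,Z)+(|Z|-3)^+\big). \]
A \emph{path} over $w$ is a sequence $(\alpha_j,\beta_j,v_j)_{0\le j\le n}$ in $[0,1]^2\times\Tb^2$ with
\begin{equation}\label{eq:path}
\alpha_{j-1}=\frac1{a_j+\alpha_j},\qquad \beta_j=\frac1{a_j+\beta_{j-1}},\qquad v_j=T_{a_j}v_{j-1}.
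\end{equation}
The word $w$ is \emph{$\eps$-admissible at $v$} if $m\ge\eps$ along some path over $w$ with $v_0=v$. The empty word is declared admissible everywhere. We consider the transfer operator
\[ \Gc_{s,\eps}F(v)=\sum_{w\ \eps\text{-admissible at }v}\frac{F(T_wv)}{q(w)^{2s}} \]
and its critical exponent
\[ \delta(\eps)=\inf\Big\{s>0:\int_{\Tb^2}\Gc_{s,\eps}\ib\,dv<\infty\Big\}. \]
The function $\delta$ is non-increasing, and we write $\delta(\eps\pm)$ for its one-sided limits. Its definition makes no reference to a target. Our main result is the following.

\begin{thmL}\label{thmA}
Let $0<\eps<1/4$. For every irrational number $y$,
\[ \dim_H\Bad_y(\eps)=\delta(\eps+)>\tfrac12 . \]
If $\delta$ is continuous at $\eps$, hence for all but countably many $\eps$, the set $\{x:M(x,y)\ge\eps\}$ has the same dimension.
\end{thmL}

No Diophantine condition is imposed on $y$, so Liouville targets are included. Theorem \ref{thmA} is a special case of an exact slicing theorem.

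\begin{thmL}\label{thmB}
Let $0<\eps<1/4$. Then $\dim_H\Bad(\eps)=1+\delta(\eps+)$. Moreover, for every $(y_0,y_1)\in\Rb^2\setminus\Qb^2$, the line $y=y_0+y_1x$ meets $\Bad(\eps)$ in a set of Hausdorff dimension exactly $\delta(\eps+)$.
\end{thmL}

Rational targets can behave differently: for instance, $M(x,0)$ may exceed $1/4$. The difference disappears for large denominators.

\begin{thmL}\label{thmC}
Suppose that $\delta$ is continuous at $\eps\in(0,1/4)$. Then $\dim_H\Bad_y(\eps)$ tends to $\delta(\eps)$ as the denominator of $y\in\Qb$ tends to infinity.
\end{thmL}

Let us describe the approach. A target $y$ gives the starting point $v=(y,0)$, and we have to count the words admissible at this one point. Large partial quotients, excursions near rational points of $\Tb^2$, and oscillating functions on $\Tb^2$ all contribute with exponent $1/2$. Since $\delta(\eps)>1/2$, all three can be controlled. The central step is a flattening estimate, which says that the endpoints $T_wv$ of admissible words cannot concentrate on a set of dimension less than $2$. It shows that no irrational point has exponentially more admissible words than the average. For the lower bound, we prune an eigenfunction of a finite subsystem, and obtain a set that reproduces itself outside a small exceptional part. Flattening then shows that this part is rarely visited.

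Several ideas come from earlier work. Our height function is in the spirit of Eskin--Margulis \cite{EM}. Raising the dimension of a measure on the torus step by step, through projection estimates, is the strategy of Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM}; see also B\'enard--He \cite{BH}. These works treat random walks with independent steps, whereas here the allowed steps depend on the position. The weighted Fourier estimate of Lemma \ref{lem:schur} is a variant of the argument of Gabber--Galil \cite{GG}. The final counting induction is of the type used by Peres--Schlag \cite{PS} and Rosenfeld \cite{Ros}.

\medskip

The paper is arranged as follows. In \S\ref{sec:system} we relate $M$ to the system \eqref{eq:path}. In \S\ref{sec:height} we introduce the height function, and in \S\ref{sec:flat} we prove the flattening estimate. Finite subsystems and their spectrum are studied in \S\ref{sec:spectrum}. The three theorems are proved in \S\ref{sec:dim}. Two elementary arithmetical proofs are postponed to \S\ref{sec:app}.

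\section{The two-sided Ostrowski system}\label{sec:system}

\subsection{Arithmetical identities}
Let $J(X,Y)=(Y,-X)$, and let $\tilde w$ be the mirror image of $w$. We have $JT_a^{-1}=-T_aJ$, and we shall freely use the classical relations
\begin{gather*}
q(u)q(w)\le q(uw)\le 2q(u)q(w),\qquad q(\tilde w)=q(w),\qquad |T_w^{\pm1}e|\le 2q(w)|e|,\\
T_w^{\mathsf T}=T_{\tilde w},\qquad (T_w^{\mathsf T})^{-1}=\pm JT_wJ^{-1}.
\end{gather*}
At most two words share the same first row of $T_w$. Hence at most $3Q^2$ words satisfy $q(w)\le Q$. The \emph{cylinder} of $w$, formed by the numbers whose continued fraction expansion starts with $w$, is an interval of length between $q(w)^{-2}/2$ and $q(w)^{-2}$.

Taking $|Z|\le1/2$ shows that $m\le1/2$, so the minimum defining $m$ is attained with $|Z|\le4$. Thus $m$ is Lipschitz. We denote by $L$ a Lipschitz constant for the sup metric. We also have the symmetry
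\begin{equation}\label{eq:sym}
m(\beta,\alpha,\pm Jv)=m(\alpha,\beta,v).
\end{equation}

The next two statements are proved in \S\ref{sec:app}.

\begin{prop}\label{prop:coding}
Let $v=(y_0,y_1)\in\Rb^2\setminus\Zb^2$. For $x=[0;a_1,a_2,\dots]$, put $\alpha_n=[0;a_{n+1},\dots]$, $\beta_n=q_{n-1}/q_n$ and $v_n=T_{a_1\cdots a_n}v$. Let $y=y_0+y_1x$. If $y\notin\Zb x+\Zb$, which excludes countably many $x$, then
\[ M(x,y)=\liminf_{n\to\infty}m(\alpha_n,\beta_n,v_n). \]
\end{prop}

\begin{lem}\label{lem:count}
There is an absolute constant $C$ such that, for $Q\ge2$ and $e\in\Rb^2\setminus\{0\}$,
\[ \sum_{q(w)\le Q}\frac1{|T_we|}\le \frac{C\,Q\log Q}{|e|}. \]
\end{lem}

\begin{rem}
The $n$-th iterate of the Ostrowski map sends $(x,y)$ to $(\alpha_n,X+\alpha_nY)$ for a suitable lift $(X,Y)$ of $v_n$; see \eqref{eq:XY}. In this sense \eqref{eq:path} is a two-sided version of that map.
\end{rem}

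\subsection{Admissible words}

\begin{lem}\label{lem:adm}
\begin{enumerate}
\item If $uw$ is $\eps$-admissible at $v$, then $u$ is so at $v$, and $w$ is so at $T_uv$.
\item If $w$ is $\eps$-admissible at $v$, then $\tilde w$ is so at $JT_wv$.
\item If $e\in\Rb^2$ and $u$ is a prefix of $w$, then $|T_ue|\le\max(|e|,|T_we|)$. In particular, a word $w$ that is $\eps$-admissible at $v$ is $(\eps-2Lq(w)|e|)$-admissible at $v+e$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item is clear. For (2), use \eqref{eq:sym} and the reversed path $(\beta_{n-j},\alpha_{n-j},(-1)^jJv_{n-j})$. For (3), note that $T_a$ preserves the cone $\{XY\ge0\}$ and does not decrease the norm on it. The same holds for $T_a^{-1}$ and $\{XY\le0\}$. The vector $T_ue$ lies in one of these two cones.
\end{proof}

\begin{lem}\label{lem:half}
For $0<\eps<1/4$ we have $1/2<\delta(\eps)\le1$.
\end{lem}

\begin{proof}
The upper bound holds because $\sum_wq(w)^{-2s}$ converges for $s>1$.

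We have $m(0,0,(\frac12,\frac12))=\frac14$. Hence there is $0<r<1/2$ such that $m\ge\eps$ on $[0,r]^2\times I^2$, where $I=[\frac12-r,\frac12+r]$. Call a segment \emph{crossing} if it lies in $I^2$, projects onto $I$, and has slope $\beta\in[0,1]$. Let $a\ge2/r$. The first coordinate of the image of a crossing segment under $T_a$ covers an interval of length $2r(a+\beta)$. This interval contains at least $r(a+\beta)$ integer translates of $I$. So a proportion at least $r$ of the segment is mapped onto crossing segments modulo $\Zb^2$.

It follows that a word of length $n$ whose letters are at least $2/r$ is $\eps$-admissible on a set of measure at least $4r^{n+2}$. Since $q(w)\le\prod(a_j+1)$,
\[ \int\Gc_{s,\eps}\ib\,dv\ge4r^2\sum_{n\ge0}\Big(r\sum_{a\ge2/r}(a+1)^{-2s}\Big)^n . \]
This diverges for some $s>1/2$.
\end{proof}

\section{Height function and transfer operator}\label{sec:height}

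In this section and the next one, we fix $0<\gamma\le1/4$ and consider exponents $s$ with
\[ 1+2\gamma\le 2s\le4 . \]
Closeness to rational points is measured by the \emph{height function}
\[ V_D(v)=\sum_{l=1}^D\frac1{l^2\|lv\|}\in[2,\infty],\qquad v\in\Tb^2,\ D\ge1 . \]
It is continuous with values in $[2,\infty]$, invariant under $J$, and its integral is bounded independently of $D$. It is finite except at the torsion points of order at most $D$. No constant below depends on $D$.

\subsection{A drift inequality}

\begin{lem}\label{lem:drift}
Let $R\ge1$, let $\Wc$ be a set of words with $q(w)\ge R$, and let $\Wc^-$ be the set of their proper prefixes. With $C$ depending only on $\gamma$, we have
\[ \sum_{w\in\Wc}\frac{V_D(T_wv)}{q(w)^{2s}}\le CR^{-\gamma}V_D(v)+C\sum_{u\in\Wc^-}q(u)^{-2s}\min\big(1,q(u)/R\big)^\gamma . \]
\end{lem}

\begin{proof}
It is enough to prove the inequality with $\|\cdot\|^{-1}$ in place of $V_D$, and then to apply it to the points $lv$. Represent points of $\Tb^2$ in $[-\frac12,\frac12)^2$. Say that a letter $a$ \emph{wraps} at $z=(t,t')$ if $at+t'\notin[-\frac12,\frac12)$. We claim that
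\begin{equation}\label{eq:wrap}
\sum_{a\text{ wraps at }z}a^{-1-\gamma}\|T_az\|^{-1}\le C .
\end{equation}
If $a$ wraps and $a|t|<1/4$, then $\frac12\le|at+t'|\le\frac34$, so $\|T_az\|\ge1/4$. Other wrapping letters occur in a range $[A,2A)$ only if $|t|\ge1/(8A)$. In that case $\|T_az\|\ge|t|$. For $|t|\le r\le1/2$, at most $(A|t|+2)(2r/|t|+1)\le51Ar$ letters of the range satisfy $\|at+t'\|\le r$. The sum of $\|T_az\|^{-1}$ over the range is therefore $O(A\log 2A)$, which gives \eqref{eq:wrap}.

Lemma \ref{lem:count} yields
\begin{equation}\label{eq:nowrap}
\sum_wq(w)^{-1-\gamma}|T_we|^{-1}\le C|e|^{-1}.
\end{equation}
If no letter of $w$ wraps along the orbit of $v$, then $\|T_wv\|=|T_wv|$. By \eqref{eq:nowrap}, such words of $\Wc$ contribute at most $CR^{-\gamma}\|v\|^{-1}$.

Write any other word of $\Wc$ as $uaw'$, where $a$ is the last wrapping letter. Since $q(aw')\ge R/(2q(u))$,
\[ q(uaw')^{-2s}\le q(u)^{-2s}\min\big(1,2q(u)/R\big)^\gamma\,\big(a\,q(w')\big)^{-1-\gamma}. \]
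We sum over $w'$ by \eqref{eq:nowrap}, and then over $a$ by \eqref{eq:wrap}.
\end{proof}

We shall use two special cases repeatedly. Taking for $\Wc$ the letters $a\ge H$, we get
\begin{equation}\label{eq:letters}
\sum_{a\ge H}a^{-2s}V_D(T_av)\le CH^{-\gamma}V_D(v).
\end{equation}
Call $w$ a \emph{$Q$-stopping word} if $q(w)\ge Q$ and all its proper prefixes $u$ satisfy $q(u)<Q$. If $\Wc$ consists of $Q$-stopping words, the sum in Lemma \ref{lem:drift} is at most
\begin{equation}\label{eq:stop}
CQ^{-\gamma}V_D(v)+CQ^2 .
\end{equation}

\subsection{Regular parameters}

\begin{defn}
The pair $(s,\eps)$ is \emph{regular} if $\Gc_{s,\eps}\ib\le C_0V_{D_0}$ everywhere on $\Tb^2$, for some constants $C_0$ and $D_0$.
\end{defn}

Regularity persists when $s$ or $\eps$ increases. It holds for $s>1$, and it implies $s\ge\delta(\eps)$.

Until the end of \S\ref{sec:flat}, we suppose that $(s,\eps_1)$ is regular and that $\eps_2>\eps_1$. We write $\Gc=\Gc_{s,\eps_2}$ and $V=V_D$ with $D\ge D_0$. We denote by $\Gc^R$ the part of $\Gc$ formed by the words with $q(w)\ge R$. Constants $C$ may now depend on $C_0$.

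\begin{lem}\label{lem:green}
We have $\Gc V\le CV$ and $\Gc\ib\le CV^{1-\gamma/4}$. The words containing a letter at least $H$ contribute at most $CH^{-\gamma}V$ to $\Gc V$.
\end{lem}

\begin{proof}
Prefixes of admissible words are admissible. So Lemma \ref{lem:drift} gives $\Gc V\le CV+C\Gc\ib\le CV$. Next, cut each word with $q(w)\ge Q$ after its $Q$-stopping prefix. By \eqref{eq:stop} and regularity, $\Gc\ib\le CQ^2+CQ^{-\gamma}V$, and we choose $Q=V(v)^{1/4}$. For the last assertion, write such a word as $uaw'$ with $a\ge H$. Then apply in turn $\Gc V\le CV$, \eqref{eq:letters}, and $\Gc V\le CV$.
\end{proof}

Given $Q,H\ge2$, we call a pair $(z,u)$ \emph{tame} if $u$ is $\eps_2$-admissible at $z$ and
\[ Q\le q(u)\le2HQ,\qquad V(z)\le H,\qquad V(T_uz)\le H . \]
We put
\[ \Bc F(z)=Q^{-2s}\sum_{u:\ (z,u)\text{ tame}}F(T_uz). \]

\begin{lem}\label{lem:tame}
\begin{enumerate}
\item For $0\le F\le1$ and $R\ge1$, we have
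\[ \Gc^{4HQR}F\le\Gc^R\Bc F+CH^{-\gamma/4}V. \]
\item Let $P\subset\Tb^2$ have diameter at most $(\eps_2-\eps_1)/(4LHQ)$. At most $CH^5Q^{2s}$ words $u$ belong to a tame pair $(z,u)$ with $z\in P$. The same holds with the condition $T_uz\in P$. In particular $\Bc\ib\le CH^5$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:green} we may discard the words with a letter at least $H$. Write a remaining word as $w'u$, where $u$ is the shortest suffix with $q(u)\ge Q$. Then $q(u)\le2HQ$ and $q(w')\ge R$. The words with $V(T_{w'}v)>H$ contribute at most
\[ \Gc(\ib_{V>H}\,\Gc\ib)\le CH^{-\gamma/4}\Gc V. \]
Those with $V(T_{w'u}v)>H$ contribute at most $H^{-1}\Gc V$. For all the others, $(T_{w'}v,u)$ is tame.

(2) We may assume that some $z_0\in P$ has $V(z_0)\le H$. By Lemma \ref{lem:adm}(3), all the words in question are $\eps_1$-admissible at $z_0$. Their number is at most
\[ (2HQ)^{2s}\Gc_{s,\eps_1}\ib(z_0)\le CH^5Q^{2s}. \]
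The condition $T_uz\in P$ reduces to the previous one by Lemma \ref{lem:adm}(2).
\end{proof}

\section{Flattening}\label{sec:flat}

We now show that the endpoints of long admissible words avoid small sets. It is essential that the exponents $K$ and $c$ below do not depend on $s$.

\begin{prop}\label{prop:flat}
Let $0<t<2$. There are $K\ge1$ and $c>0$, depending only on $\gamma$ and $t$, with the following property. Let $(s,\eps_1)$ be regular and let $\eps_2>\eps_1$. For all sufficiently small $\rho$, all $D\ge\rho^{-K}$, and every set $B\subset\Tb^2$ covered by at most $\rho^{-t}$ balls of radius $\rho$,
\[ \Gc_{s,\eps_2}^{\rho^{-K}}\ib_B\le\rho^c\,V_D . \]
\end{prop}

\begin{proof}
If the statement holds for some $t$, it holds for all smaller $t$. We prove it for $t=\gamma/10$. We then show that it passes from $t$ to
\[ t'=t+\gamma\tau/2,\qquad\text{where }\tau=\min(t,2-t). \]
The values so obtained tend to $2$.

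\smallskip\noindent\emph{Step 1: the case $t=\gamma/10$.}
Take $Q=\rho^{-1/10}$, $H=\rho^{-\gamma/100}$, $Q'=2HQ$ and $D\ge\rho^{-1}$. Fix $z$ with $V(z)\le H$, and a ball of radius $\rho$. Consider the words $u$ with $q(u)\le Q'$ for which $T_uz$ lies in this ball.

We claim that the first rows of the matrices $T_u$ are collinear points of $[0,Q']^2$. Otherwise two differences of such rows form an integer matrix $N$, with entries bounded by $Q'$, such that $\|Nz\|\le2\rho$ and $1\le l=|\det N|\le2Q'^2\le D$. Multiplying by the adjugate of $N$ gives $\|lz\|\le4Q'\rho$. Hence $V(z)\ge(16Q'^5\rho)^{-1}>H$ for small $\rho$, a contradiction.

So there are at most $2(Q'+1)$ such words, and
\[ \Bc\ib_B\le CHQ^{1-2s}\rho^{-t}\le C\rho^{\gamma/20}. \]
Lemma \ref{lem:tame}(1) with $R=1$ proves the statement with $K=1$.

\smallskip\noindent\emph{Step 2: removing heavy squares.}
Suppose that the statement holds for $t$, with constants $K$ and $c$. Take
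\[ Q=\rho^{-1/3},\qquad H=\rho^{-\kappa},\qquad R=\rho^{-2K},\qquad D\ge R, \]
where $0<\kappa\le1/7$ will be chosen in terms of $c$, $\gamma$ and $\tau$. Let $B$ be covered by $\rho^{-t'}$ balls of radius $\rho$. Fix $v$ with $V(v)<\infty$, and let $\nu$ be the measure $F\mapsto\Gc^RF(v)/V(v)$. Its mass is at most $C_0$.

For each dyadic $r\in[\rho^2,\rho^{1/2}]$, fewer than $r^{-t}$ dyadic squares of side $r$ have mass larger than $C_0r^t$. By assumption, their union has mass at most $r^c$. Removing all these squares leaves a measure $\nu_0\le\nu$ with
\begin{equation}\label{eq:frost}
\nu_0(B(z,r))\le Cr^t\qquad(z\in\Tb^2,\ \rho^2\le r\le\rho^{1/2}).
\end{equation}
The mass removed is at most $C\rho^{c/2}$. Let $E_u=\{z:(z,u)\text{ is tame}\}$ and
\[ \nu_1=Q^{-2s}\sum_u(T_u)_*(\nu_0|_{E_u}). \]
By Lemma \ref{lem:tame},
\begin{equation}\label{eq:reduce}
\Gc^{4HQR}\ib_B(v)/V(v)\le\nu_1(B)+CH^5\rho^{c/2}+CH^{-\gamma/4}.
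\end{equation}

\smallskip\noindent\emph{Step 3: reduction to energies.}
Partition $\Tb^2$ into equal squares $I$ of side between $\rho/2$ and $\rho$. By Lemma \ref{lem:tame}(2), each $I$ meets at most $CH^5Q^{2s}$ of the sets $T_uE_u$. The Cauchy--Schwarz inequality gives
\[ \sum_I\nu_1(I)^2\le CH^5Q^{-2s}\sum_u(\nu_0\times\nu_0)\{(z,z'):z\in E_u,\ \|T_u(z-z')\|\le\rho\}. \]
For such a pair, $z-z'$ has a lift $e$ with $|T_ue|\le\rho$ and $|e|\le4HQ\rho\le\rho^{1/2}$.

Partition $\Tb^2$ also into equal squares $P$ of side between $\rho^{1/2}$ and $2\rho^{1/2}$. Let $\mathcal U_P$ be the set of $u$ such that $E_u$ meets $P$. Since $HQ\rho^{1/2}\to0$, Lemma \ref{lem:tame}(2) gives $\#\mathcal U_P\le CH^5Q^{2s}$. Let $\mu_P$ be the restriction of $\nu_0$ to the tripled square $3P$, lifted to $\Rb^2$ and convolved with the uniform probability measure on $[-\rho^2,\rho^2]^2$. This convolution moves $T_u(z-z')$ by at most $8HQ\rho^2\le\rho$.

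Write $\mathcal E(\mu)=\iint|z-z'|_2^{-t}\,d\mu\,d\mu$, where $|\cdot|_2$ is the Euclidean norm. We obtain
\begin{equation}\label{eq:energy}
\sum_I\nu_1(I)^2\le CH^5\rho^t\sum_PQ^{-2s}\sum_{u\in\mathcal U_P}\mathcal E\big((T_u)_*\mu_P\big).
\end{equation}
By \eqref{eq:frost}, the measure $\mu_P$ has density at most $C\rho^{2t-4}$, and it gives mass at most $Cr^t$ to balls of radius $r$. Hence
\[ \mathcal E(\mu_P)\le C\log(1/\rho)\,\nu_0(3P). \]

\smallskip\noindent\emph{Step 4: contraction of the energy.}
Since $0<\tau\le1$, H\"older's inequality and Lemma \ref{lem:count} give, for $e\ne0$,
\begin{align*}
Q^{-2s}\sum_{u\in\mathcal U_P}|T_ue|^{-\tau}&\le(Q^{-2s}\#\mathcal U_P)^{1-\tau}\Big(Q^{-2s}\sum_{q(u)\le2HQ}|T_ue|^{-1}\Big)^\tau\\
&\le CH^5Q^{-2\gamma\tau}(\log Q)\,|e|^{-\tau}.
\end{align*}
If $t\le1$, then $\tau=t$ and we apply this with $e=z-z'$. If $t>1$, then $\tau=2-t$, and we use the formula $\mathcal E(\mu)=c_t\int|\hat\mu(\xi)|^2|\xi|_2^{t-2}d\xi$ of \cite[Chapter 3]{Mat}. It gives
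\[ \mathcal E\big((T_u)_*\mu\big)=c_t\int|\hat\mu(\xi)|^2\,|T_uJ^{-1}\xi|_2^{-\tau}\,d\xi, \]
and we apply the same bound with $e=J^{-1}\xi$. In both cases
\[ Q^{-2s}\sum_{u\in\mathcal U_P}\mathcal E\big((T_u)_*\mu_P\big)\le CH^5Q^{-2\gamma\tau}(\log Q)\,\mathcal E(\mu_P). \]

The set $B$ meets at most $C\rho^{-t'}$ squares $I$. So \eqref{eq:energy} yields
\[ \nu_1(B)^2\le CH^{10}\rho^{t-t'+2\gamma\tau/3}\log^2(1/\rho)=CH^{10}\rho^{\gamma\tau/6}\log^2(1/\rho). \]
For $\kappa$ small enough, each term on the right of \eqref{eq:reduce} is bounded by a positive power of $\rho$. This proves the statement for $t'$, with $2K+1$ in place of $K$.
\end{proof}

\section{Spectrum of a finite subsystem}\label{sec:spectrum}

In this section we extract a finite subsystem with almost full exponent. We then turn an $L^2$ eigenfunction of its transfer operator into an inequality that holds at individual points.

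\subsection{A finite subsystem}

\begin{prop}\label{prop:finite}
Let $0<\eps_2<\eps_3<1/4$ and $1/2<s<\delta(\eps_3)$. For arbitrarily large $Q$, there are a finite set $\Sc$ of words of equal length with $Q\le q(w)<2Q$, and $Q^2$-Lipschitz functions $\chi_w:\Tb^2\to[0,1]$ for $w\in\Sc$, with the following properties.
\begin{enumerate}
\item Let $w_1,w_2,\dots$ be a finite or infinite sequence in $\Sc$ such that $\chi_{w_j}(T_{w_1\cdots w_{j-1}}z)>0$ for all $j$. If it is finite, its concatenation is $\eps_2$-admissible at $z$. If it is infinite, then on every path over it with $v_0=z$ we have $m\ge\eps_2$ from the second block on.
\item The operator $\Ac F=\sum_{w\in\Sc}\chi_w\cdot F\circ T_w$ has spectral radius $\lambda\ge Q^{2s}$ on $L^2(\Tb^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $s<s'<\delta(\eps_3)$ and $0<r<1/100$ with $31Lr\le\eps_3-\eps_2$. Represent points of $\Tb^2$ in $[0,1)^2$, and partition $[0,1]^2\times[0,1)^2$ into finitely many boxes of side at most $r$. Only paths along which $m\ge\eps_3$ are considered here.

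A path over $w$ determines a \emph{branch} $(w,b)$, where $b\in\Zb^2$ is such that the affine map $g(z)=T_wz-b$ sends the representative of $v_0$ to that of $v_n$. The set of $v_0$ giving a fixed branch has measure at most $1/q(w)$. As $s'<\delta(\eps_3)$, the sum of $q(w)^{-2s'-1}$ over all branches diverges.

Call a path a \emph{loop} if it starts and ends in the same box. By jumping to the last visit of the current box, we cut any path into a bounded number of loops separated by single steps. A letter $a$ has at most $a+1$ branches, so the sum over one-letter branches converges. Therefore the sum over the branches of loops at some box diverges. Words with $q(w)<2Q$ have length $O(\log Q)$. So for arbitrarily large $Q$ there is a set $\Gamma$ of such branches, with words of equal length, $Q\le q(w)<2Q$, and
\[ \#\Gamma\ge Q^{2s'+1}/(\log Q)^4 . \]

Let $\Sc$ be the set of these words, and let $z^*$ be the centre of the last two coordinates of the box. Take a Lipschitz function $\psi:\Rb^2\to[0,1]$ that equals $1$ for $|z-z^*|\le20r$ and $0$ for $|z-z^*|\ge30r$. Using the lift $z$ nearest to $z^*$, put
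\[ \chi_w(z)=\sum_{b:\,(w,b)\in\Gamma}\psi(z)\,\psi(T_wz-b). \]
At most one term is non-zero, and $\chi_w$ is $Q^2$-Lipschitz for large $Q$.

(1) Suppose that $\chi_w(z)>0$. The orbit of $z$ is within $31r$ of the corresponding loop at both ends, hence throughout by Lemma \ref{lem:adm}(3). Changing $\beta_0$ moves $\beta_n$ by at most $Q^{-2}\le r$, and changing $\alpha_n$ moves $\alpha_0$ by at most as much. So at a junction between two blocks, $\alpha$ and $\beta$ are within $2r$ of their values on the adjacent loops. The same then holds inside the blocks, because the maps $t\mapsto1/(a+t)$ are $1$-Lipschitz. For a finite sequence, we take the first $\beta$ and the last $\alpha$ in the box. The choice of $r$ gives (1).

(2) Let $\mathcal C$ be the family of segments
\[ \{z^*+(t,c+\beta t):|t|\le10r\},\qquad|c|\le2r,\quad\beta\in[0,1]. \]
We have $\psi=1$ on all of them. Fix $\ell\in\mathcal C$ and a branch $g$ in $\Gamma$. There is $z_0$ such that $z_0$ and $gz_0$ are within $r/2$ of $z^*$. The vector $e=(-p_n/q_n,1)$ satisfies $|T_we|=1/q_n$. Solving a linear system of determinant at least $1$, we find that the line $z_0+\Rb e$ meets $\ell$ at a point $z_1$ with $|z_1-z_0|\le3r$. Thus $|z_1-z^*|\le4r$ and $|gz_1-z^*|\le r$.

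The segment $g\ell$ has slope in $[0,1]$, and $g$ multiplies horizontal lengths on $\ell$ by $q_n+\beta p_n\in[Q,4Q]$. So $g$ maps a part of $\ell$, of proportion at least $1/(4Q)$, onto a member of $\mathcal C$. By induction, the mean of $\Ac^k\ib$ on each member of $\mathcal C$ is at least $(\#\Gamma/4Q)^k$. Integrating over the horizontal members gives $\lambda\ge\#\Gamma/(4Q)\ge Q^{2s}$ for large $Q$.
\end{proof}

\subsection{An eigenfunction}

\begin{lem}\label{lem:schur}
There is an absolute constant $C$ such that, for $F\ge0$,
\[ \|\Ac F\|_2\le CQ\log Q\,\|F\|_2+12Q^2\|F\|_1 . \]
If $\lambda>CQ\log Q$, there is a non-zero $\varphi\ge0$ in $L^2$ with $\Ac\varphi=\lambda\varphi$.
\end{lem}

\begin{proof}
We have $\Ac F\le\sum_{q(w)\le2Q}F\circ T_w$. The mean of $F$ contributes at most $12Q^2\|F\|_1$ to the norm of this sum. On the non-zero Fourier modes, the sum acts by the matrix with entries $\#\{w:T_w^{\mathsf T}\xi=\xi'\}$. By Lemma \ref{lem:count}, the sums over $w$ of $|T_w^{\mathsf T}\xi|^{-1}$ and of $|(T_w^{\mathsf T})^{-1}\xi|^{-1}$ are both $O(Q\log Q/|\xi|)$. Schur's test with the weight $1/|\xi|$ gives the inequality.

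For $|\zeta|>\lambda$, the Neumann series shows that $|(\zeta-\Ac)^{-1}F|\le(|\zeta|-\Ac)^{-1}|F|$. The spectrum meets the circle $|\zeta|=\lambda$. Hence the positive operators $(\zeta-\Ac)^{-1}$ are unbounded as $\zeta\downarrow\lambda$. This provides $\varphi_k\ge0$ with $\|\varphi_k\|_2=1$ and $\|\Ac\varphi_k-\lambda\varphi_k\|_2\to0$. By the inequality, $\int\varphi_k$ stays away from $0$. Any weak limit point of $(\varphi_k)$ is suitable.
\end{proof}

\subsection{Pruning}
The function $\varphi$ is defined only almost everywhere, whereas the orbit of a given target is countable. The next proposition bridges this gap.

\begin{prop}\label{prop:prune}
Suppose that $\lambda\ge Q^{1+2\gamma}$ and that $Q$ is large in terms of $\gamma$. There are constants $0<\omega<\omega_1$ and $C$, and a set $U\subset\Tb^2$ of positive measure, with the following property. For each large $j$, putting $\rho=Q^{-6j}$, there are a function $G\ge0$ and a set $B$ such that:
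\begin{enumerate}
\item the set $\{G>0\}$ is open and contains $U$, and $\omega\le G\le\omega_1$ on it;
\item $\Ac G\ge\lambda G/8$ at every point outside $B$;
\item $B$ is covered by $\rho^{-2+\gamma/4}$ balls of radius $\rho$, and $\ib_B\le\phi$ for a continuous function $\phi$ with $\|\phi\|_2\le C\rho^{\gamma/6}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Ac'=4\Ac/\lambda$. If $F\ge0$ vanishes outside a set of measure at most $Q^{-2}$, then $\|F\|_1\le Q^{-1}\|F\|_2$. For such $F$, Lemma \ref{lem:schur} gives
\begin{equation}\label{eq:small}
\|\Ac'F\|_2\le Q^{-\gamma}\|F\|_2\le\tfrac12\|F\|_2 .
\end{equation}

Choose $b>0$ such that $\{0<\varphi\le b\}$ has measure at most $Q^{-2}/4$. For a small $\omega>0$, take a Lipschitz function $\varphi^*$ with $\|\varphi^*-\varphi\|_2\le\omega^2$, and set $F_0=(\varphi^*-\omega)^+$. Then $\|F_0-\varphi\|_2\le2\omega$. The set $\{F_0>0,\ \varphi\le b\}$ has measure at most $Q^{-2}/4+\omega^2$. Define
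\[ F_{j+1}=\min\big(F_0,(\Ac'F_j-\omega)^+\big). \]
This is a non-increasing sequence of non-negative functions, and $F_j$ has Lipschitz constant $O(Q^{5j})$.

Let $d_j=F_0-F_j$ and $E=|(1-\Ac')(F_0-\varphi)+\omega|$. Then $\|E\|_2\le C_Q\,\omega$, where $C_Q$ depends only on $Q$. Since $\Ac'\varphi=4\varphi$, we have almost everywhere
\begin{equation}\label{eq:dj}
d_{j+1}\le(E+\Ac'd_j-3\varphi)^+ .
\end{equation}
We claim that, if $\omega$ is small, then $\|d_j\|_2\le2\|E\|_2$ and $\{d_j>0\}$ has measure at most $Q^{-2}$, for all $j$. This holds for $j=0$. If it holds for $j$, then $\|E+\Ac'd_j\|_2\le2\|E\|_2$ by \eqref{eq:small}, so \eqref{eq:dj} gives the first bound for $j+1$. Where $d_{j+1}>0$, we have $F_0>0$, and either $\varphi\le b$ or $E+\Ac'd_j>3b$. This set has measure at most
\[ Q^{-2}/4+\omega^2+(2\|E\|_2/3b)^2\le Q^{-2}, \]
and the claim follows.

The differences $e_j=F_j-F_{j+1}$ vanish outside $\{d_{j+1}>0\}$ and satisfy $e_{j+1}\le\Ac'e_j$. So $\|e_j\|_2\le CQ^{-\gamma j}$ by \eqref{eq:small}.

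Put $\omega'=\omega/(48Q^2)$ and $U=\{\lim F_j>\omega'\}$. Since $\|\lim F_j-\varphi\|_2=O(\omega)$, the set $U$ has positive measure for small $\omega$. We now fix $\omega$ and set
\[ G=(F_j+\omega)\ib_{F_j>\omega'},\qquad B=\{e_j>\omega'/2\},\qquad\phi=2e_j/\omega' . \]
Item (1) is clear.

For (2), note that $F_j\le G+\omega'$ and $\Ac'\ib\le12Q^2$, so that $\Ac'G\ge\Ac'F_j-\omega/4$. At a point outside $B$ with $G>0$, we have $F_{j+1}\ge F_j-\omega'/2>0$. At such a point $\Ac'F_j\ge F_{j+1}+\omega$, and therefore $\Ac'G\ge F_j+\omega/2\ge G/2$.

For (3), we have $Q^{-\gamma j}=\rho^{\gamma/6}$. For large $j$, the Lipschitz bound shows that $e_j>\omega'/4$ on the $\rho$-neighbourhood of $B$. This neighbourhood thus has measure $O(\rho^{\gamma/3})$. The centres of the required balls are given by a maximal $\rho$-separated subset of $B$.
\end{proof}

\section{Hausdorff dimension estimates}\label{sec:dim}

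Throughout this section $0<\eps<1/4$. For $v=(y_0,y_1)\in\Rb^2\setminus\Zb^2$, we write $M_v(x)=M(x,y_0+y_1x)$ for $x\in(0,1)$.

\subsection{The upper bound}
We first show that the bound in the mean which defines $\delta$ implies a pointwise bound.

\begin{prop}\label{prop:regular}
For every $s>\delta(\eps-)$, there is $\eps_1<\eps$ such that $(s,\eps_1)$ is regular.
\end{prop}

\begin{proof}
Let $\sigma$ be the infimum of the exponents with this property. Then $1/2<\delta(\eps-)\le\sigma\le1$. Suppose that $\sigma>\delta(\eps-)$. Choose $0<\kappa<1/2$ and $\eps_0<\eps$ with
\[ \int\Gc_{\sigma-\kappa,\eps_0}\ib\,dv<\infty, \]
and choose $\gamma$ with $2\sigma\ge1+3\gamma$. Let $s\in(\sigma,2)$. Take $\eps_0\le\eps_1<\eps_2<\eps$ with $(s,\eps_1)$ regular. We use the notation of \S\ref{sec:height}. All the exponents below depend only on $\gamma$ and $\kappa$.

Let $K,c$ be given by Proposition \ref{prop:flat} for $t=2-\kappa/7$. For small $\rho$, take
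\[ Q=\rho^{-1/3},\qquad H=\rho^{-\min(c/10,\,\kappa/12)},\qquad D\ge\rho^{-K}, \]
and let $B=\{\Bc\ib>Q^{-\kappa}\}$. By Lemma \ref{lem:adm}(3), at each point within $\rho$ of $B$ there are more than $Q^{2s-\kappa}$ words that are $\eps_1$-admissible and satisfy $q(u)\le2HQ$. The integral over $\Tb^2$ of the number of such words is $O((HQ)^{2\sigma-2\kappa})$. So the $\rho$-neighbourhood of $B$ has measure at most $CH^2Q^{-\kappa}\le C\rho^{\kappa/6}$, and $B$ is covered by $\rho^{-t}$ balls of radius $\rho$.

We have $\Bc\ib\le Q^{-\kappa}+CH^5\ib_B$. With $R=\rho^{-K-1}$, Lemma \ref{lem:tame}(1) and Proposition \ref{prop:flat} give
\[ \Gc^R\ib\le C(Q^{-\kappa}+H^5\rho^c+H^{-\gamma/4})V\le R^{-c_1}V \]
for some $c_1\in(0,\gamma]$. Put $Y=R^2$. By Lemma \ref{lem:drift},
\[ \Gc^YV\le CY^{-\gamma}V+CR^{-\gamma}\Gc\ib+C\Gc^R\ib\le CY^{-c_1/2}V . \]

Let $\eta=c_1/16$ and $s'=s-\eta$, so that $2s'\ge1+2\gamma$. Let $\Tc$ be the part of $\Gc_{s',\eps_2}$ formed by the $Y$-stopping words. The words with $q(w)\le Y^2$ contribute at most $Y^{4\eta}\Gc^YV\le CY^{-c_1/4}V$ to $\Tc V$. Each of the others consists of a prefix with $q<Y$ followed by a letter larger than $Y/2$. By \eqref{eq:letters}, they contribute at most $CY^{2\eta-\gamma}\Gc V$. Hence $\Tc V\le V/2$ once $\rho$ is small.

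Every word is a product of $Y$-stopping words followed by a word with $q<Y$. Therefore
\[ \Gc_{s',\eps_2}\ib\le3Y^2\sum_{n\ge0}\Tc^nV\le6Y^2V . \]
So $(s-\eta,\eps_2)$ is regular. Since $\eta$ does not depend on $s$, we may take $s<\sigma+\eta$. This contradicts the definition of $\sigma$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $s>\delta(\eps-)$. There is $D$ such that $\dim_H\{M_v\ge\eps\}\le s$ whenever $v$ is not a torsion point of order at most $D$.
\end{prop}

\begin{proof}
Take $\eps_1<\eps$ and $D$ with $\Gc_{s,\eps_1}\ib\le CV_D$. By Proposition \ref{prop:coding}, all but countably many $x$ with $M_v(x)\ge\eps$ have the following property. The expansion of $x$ has a prefix $u$ such that all its further prefixes $uw$ have $w$ $\eps_1$-admissible at $T_uv$. For fixed $u$, the $s$-th powers of the lengths of these cylinders have sum at most $CV_D(T_uv)<\infty$. The set of points lying in infinitely many of them has zero $s$-dimensional Hausdorff measure.
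\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
Let $0<\eps^*<\eps$ and $0<s^*<\delta(\eps-)$. There is a non-empty open set $O\subset\Tb^2$ with the following property. If $v\notin\Zb^2$ and $T_uv\in O$ for some word $u$, then $\dim_H\{M_v>\eps^*\}\ge s^*$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of the parameters.}
Put $\sigma=\delta(\eps-)$ and choose $\gamma$ with $2\sigma\ge1+4\gamma$. Let $K,c$ be given by Proposition \ref{prop:flat} for $t=2-\gamma/4$. We may take $K$ to be an integer. Choose $\eta>0$ with
\[ 10K\eta\le\min(c,\gamma),\qquad\sigma-2\eta>s^*, \]
and put $s=\sigma+\eta$. By Proposition \ref{prop:regular}, there are $\eps^*<\eps_1<\eps_2<\eps_3<\eps$ with $(s,\eps_1)$ regular.

Since $\delta(\eps_3)\ge\sigma$, Proposition \ref{prop:finite} provides $\Sc$ and $\Ac$ with $\lambda\ge Q^{2\sigma-2\eta}\ge Q^{1+2\gamma}$. Put $\Lambda=\lambda/32$. We fix $Q$ so large that Proposition \ref{prop:prune} applies and
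\begin{equation}\label{eq:Q}
64\le Q^\eta,\qquad(4Q)^{2s}\le Q^{5\eta}\Lambda,\qquad(4Q)^{2s^*}\le\Lambda,\qquad\Ac V_D\le\tfrac\Lambda2V_D+C
\end{equation}
for all $D$. The last inequality holds for large $Q$ because Lemma \ref{lem:drift} gives $\Ac V_D\le C_\gamma(Q^{2s-\gamma}V_D+Q^6)$, and $2s-\gamma<2\sigma-2\eta$.

Let $j$ be large, and let $\rho$, $G$, $B$, $\phi$ be as in Proposition \ref{prop:prune}. Put $k=6Kj$, so that $Q^k=\rho^{-K}$, and take $V=V_D$ with $D\ge\rho^{-K}$. No constant below depends on $j$.

A product of $k$ words of $\Sc$ satisfies $Q^k\le q\le(4Q)^k$, and it determines its factors. By Propositions \ref{prop:finite}(1) and \ref{prop:flat},
\begin{equation}\label{eq:avoid}
\Ac^k\ib_B\le(4Q)^{2sk}\rho^cV\le\Lambda^k\rho^{c-5\eta K}V\le\Lambda^k\rho^{c/2}V .
\end{equation}
Since $\|\Ac^n\|\le C(2\lambda)^n$ on $L^2$, the continuous function $\Psi=\sum_{n<k}\Lambda^{-n}\Ac^n\phi$ satisfies
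\[ \|\Psi\|_2\le C\,64^k\rho^{\gamma/6}\le C\rho^{\gamma/6-\eta K}, \]
which tends to $0$ as $j\to\infty$. Recall that $U$ has positive measure and that $\int V$ is bounded. So there is $C_1$ such that, for large $j$, the open set
\[ O=\{G>0\}\cap\{\Psi<\omega/(2\omega_1)\}\cap\{V<C_1\} \]
is not empty.

\smallskip\noindent\emph{Step 2: an infinite tree.}
Fix $z\in O$. The \emph{weight} of $(w_1,\dots,w_n)\in\Sc^n$ is $\prod_i\chi_{w_i}(T_{w_1\cdots w_{i-1}}z)\in[0,1]$, and its \emph{endpoint} is $T_{w_1\cdots w_n}z$. Let $\mathcal X_n\subset\Sc^n$, for $n\ge1$, be arbitrary sets with
\begin{equation}\label{eq:forbid}
\#\mathcal X_n\le(\omega/\omega_1)\Lambda^n .
\end{equation}
We build a tree rooted at the empty sequence. Its level $n+1$ consists of those extensions of elements of level $n$ that have positive weight, have their endpoint in $\{G>0\}$, and are not in $\mathcal X_{n+1}$.

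Let $\nu_n$ be the weighted sum of the Dirac masses at the endpoints of level $n$. Put $Z_n=\nu_n(G)$ and $W_n=\nu_n(V)$. We prove by induction that
\[ Z_{n+1}\ge\Lambda Z_n . \]
Assume this for all indices less than $n$. Then $Z_n\ge\omega\Lambda^n$. The mass of $\nu_i$ is at most $Z_i/\omega$, so \eqref{eq:Q} gives $W_{i+1}\le\frac\Lambda2W_i+CZ_i$. For $i<n$ it follows that $W_{i+1}/Z_{i+1}\le\frac12W_i/Z_i+C$. As $W_0/Z_0\le C_1/\omega$, we get $W_i\le C_2Z_i$ for $i\le n$.

If $n\ge k$, then \eqref{eq:avoid} gives
\[ \nu_n(B)\le\nu_{n-k}(\Ac^k\ib_B)\le\Lambda^k\rho^{c/2}W_{n-k}\le C_2\rho^{c/2}Z_n . \]
If $n<k$, then $\nu_n(B)\le\Lambda^n\Psi(z)\le Z_n/(2\omega_1)$. We fix $j$ so large that $C_2\rho^{c/2}\le1/(2\omega_1)$; this choice does not depend on $z$, $n$ or the sets $\mathcal X_n$. In both cases $\omega_1\nu_n(B)\le Z_n/2$. By Proposition \ref{prop:prune}(2),
\begin{align*}
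Z_{n+1}&\ge\nu_n(\Ac G)-\omega_1\#\mathcal X_{n+1}\\
&\ge4\Lambda\big(Z_n-\omega_1\nu_n(B)\big)-\omega\Lambda^{n+1}\ge\Lambda Z_n .
\end{align*}
This completes the induction. The tree is infinite, so it has an infinite branch.

\smallskip\noindent\emph{Step 3: Hausdorff measure.}
Let $z=T_uv\in O$. Let $E$ be the set of numbers whose expansion is $uw_1w_2\cdots$, where all the initial parts $(w_1,\dots,w_n)$ have positive weight. By Propositions \ref{prop:coding} and \ref{prop:finite}(1), all but countably many $x\in E$ satisfy $M_v(x)\ge\eps_2>\eps^*$.

Suppose that $E$ has zero $s^*$-dimensional Hausdorff measure. Cover it by non-degenerate intervals $I_i$ with $\sum|I_i|^{s^*}$ as small as we wish. For fixed $n$, the cylinders of the words $uw_1\cdots w_n$ have disjoint interiors, and lengths at least $c_u(4Q)^{-2n}$, where $c_u=q(u)^{-2}/2$. Assign to $I_i$ the level $n\ge1$ for which
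\[ c_u(4Q)^{-2n-2}<|I_i|\le c_u(4Q)^{-2n}. \]
Then $I_i$ meets at most three cylinders of that level. Let $\mathcal X_n$ be the set of sequences in $\Sc^n$ whose cylinder meets an interval of level $n$. By \eqref{eq:Q},
\[ \#\mathcal X_n\le C\,\Lambda^n\sum|I_i|^{s^*}, \]
so we can arrange that \eqref{eq:forbid} holds. An infinite branch of the tree then gives a point of $E$ that lies in no $I_i$, a contradiction.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Let $v=(y_0,y_1)\notin\Qb^2$. We first check that the points $T_uv$ are dense in $\Tb^2$. After at most one step, we reach a point $(t_0,t_{-1})$ with $t_0$ irrational. The numbers $t_1=at_0+t_{-1}$ are dense modulo $1$, and at most one of them is rational. For irrational $t_1$, the numbers $t_2=a't_1+t_0$ are dense modulo $1$. So the points $(t_2,t_1)$ are dense.

Propositions \ref{prop:upper} and \ref{prop:lower} now give, for $0<\eps^*<\eps<1/4$,
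\[ \dim_H\{M_v\ge\eps\}\le\delta(\eps-)\le\dim_H\{M_v>\eps^*\}. \]
Let $\eps$ decrease to $\eps^*$. By countable stability, $\dim_H\{M_v>\eps^*\}=\delta(\eps^*+)$, and this exceeds $1/2$ by Lemma \ref{lem:half}. This proves the assertion on lines. Taking $v=(y,0)$ proves Theorem \ref{thmA}.

It remains to compute $\dim_H\Bad(\eps)$. Almost all horizontal slices have dimension $\delta(\eps+)$. By Marstrand's inequality \cite[Corollary 7.12]{Fal}, the dimension of a planar set is at least one plus the common dimension of such a family of slices. This gives the lower bound.

For the upper bound, it is enough to show that $\dim_H\Bad(\eps)\le1+s$ for $s>\delta(\eps-)$, and then to use countable stability as above. Take $\eps_1<\eps_2<\eps$ with $\Gc_{s,\eps_1}\ib\le CV_D$. We may discard the countably many lines $x\in\Qb$, $y\in\Qb$ and $y\in\Zb x+\Zb$. By Proposition \ref{prop:coding}, we may then fix a word $u$ and a compact interval $Y$ containing no rational number of denominator at most $D$, and consider the pairs $(x,y)$ with $y\in Y$ for which $x$ starts with $u$ and all the continuations $w$ are $\eps_2$-admissible at $T_u(y,0)$.

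For each $w$, cut $Y$ into equal intervals of length comparable to $q(w)^{-2}$. Let $N_w$ be the number of those containing a point $y$ such that $w$ is $\eps_2$-admissible at $T_u(y,0)$. For large $q(w)$, Lemma \ref{lem:adm}(3) shows that $w$ is $\eps_1$-admissible at $T_u(y,0)$ for every $y$ in these $N_w$ intervals. Summing over such $w$,
\[ \sum_wN_w\,q(w)^{-2(1+s)}\le C\int_Y\Gc_{s,\eps_1}\ib(T_u(y,0))\,dy<\infty, \]
because $V_D(T_u(y,0))$ is bounded on $Y$. The products of these intervals with the cylinders of the words $uw$ have diameter $O(q(w)^{-2})$. They cover each of our pairs infinitely often, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Proposition \ref{prop:upper} shows that the upper limit is at most $\delta(\eps-)$. Let $y$ have denominator $l$. The points $T_{a_1a_2}(y,0)=((a_1a_2+1)y,a_1y)$ include all the points $(i/l,i'/l)$ with $i'$ coprime to $l$. These meet any given non-empty open set once $l$ is large. By Proposition \ref{prop:lower}, the lower limit is at least $\delta(\eps+)$.
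\end{proof}

\begin{rem}
We have not proved that $\delta$ is continuous. Continuity would remove the countable exceptional set of $\eps$ from the second assertion of Theorem \ref{thmA} and from Theorem \ref{thmC}. The first assertion of Theorem \ref{thmA}, and Theorem \ref{thmB}, hold for every $\eps$.
\end{rem}

\section{Appendix}\label{sec:app}

\subsection{Proof of Proposition \ref{prop:coding}}
Let $\theta_n=q_nx-p_n$. For $(q,p)\in\Zb^2$, put
\[ q'=q-y_1,\qquad\Delta=qx-p-y\ne0,\qquad X_n=q'\theta_n-\Delta q_n . \]
Then $Z_n=(X_n,X_{n-1})$ equals $T_{a_1\cdots a_n}(y_0+p,\,y_1-q)$. So $Z_n$ runs over all the lifts of $v_n$ as $(q,p)$ varies. Using $\alpha_n=-\theta_n/\theta_{n-1}$ and $|\theta_{n-1}|(q_n+\alpha_nq_{n-1})=1$, we find
\begin{equation}\label{eq:XY}
X_n+\alpha_nX_{n-1}=-\Delta/|\theta_{n-1}|,\qquad\beta_nX_n-X_{n-1}=-q'\theta_{n-1}(1+\alpha_n\beta_n).
\end{equation}
Hence $f(\alpha_n,\beta_n,Z_n)=|q'\Delta|$ for all $n$. Note that $M(x,y)$ is the lower limit of $|q'\Delta|$ as $|q|\to\infty$. Write $m_n=m(\alpha_n,\beta_n,v_n)$.

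A lift that attains $m_n$ has norm at most $4$. It corresponds to a pair with $|q'\Delta|\le m_n$ and $0<|\Delta|\le8/q_n$. For these pairs $|q|\to\infty$. Thus $M(x,y)\le\liminf m_n\le1/2$.

Conversely, let $|q|$ be large and $|q'\Delta|\le1$. Choose $n$ with $q_n\le|q'|<q_{n+1}$. Then $X=X_n$ satisfies $|X|\le2$. As a function of $Y$, the quantity $f(\alpha_n,\beta_n,(X,Y))$ is the absolute value of a quadratic polynomial with roots $\beta_nX$ and $-X/\alpha_n$. It is strictly concave between the roots and strictly monotone on either side. So its minimum over $Y\in X_{n-1}+\Zb$ is attained within distance $1$ of a root.

If this root is $\beta_nX$, then $|(X,Y)|\le3$, and $m_n\le|q'\Delta|$. If it is $-X/\alpha_n$, then
\[ a_{n+1}X+Y=-\alpha_{n+1}X+(Y+X/\alpha_n), \]
so $|T_{a_{n+1}}(X,Y)|\le3$, and $m_{n+1}\le|q'\Delta|$. Therefore $\liminf m_n\le M(x,y)$. \qed

\subsection{Proof of Lemma \ref{lem:count}}
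We may assume that $e=(e_1,e_2)$ has norm $1$. It suffices to show that the words with $A\le q(w)<2A$ contribute $O(A\log2A)$. For these words $|T_we|\ge1/(4A)$.

Let $1/(4A^2)\le r\le1/4$. The inequality $|T_we|\le rA$ implies $|e_1+e_2p_n/q_n|\le r$. This forces $|e_2|\ge3/4$, and it confines $p_n/q_n$ to an interval of length at most $3r$. The fractions in question are $1/(4A^2)$-separated, so there are $O(rA^2)$ such words. The same bound is trivial for $r>1/4$. Summing over the dyadic values of $r$ gives the result. \qed

\begin{thebibliography}{99}

\bibitem{BH} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv preprint, 2024.

\bibitem{BL} V.~Berth\'e and J.~Lee, \emph{Dynamics of Ostrowski skew-product: I. Limit laws and Hausdorff dimensions}, arXiv:2108.06780.

\bibitem{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).

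\bibitem{BKLR} Y.~Bugeaud, D.~H. Kim, S.~Lim and M.~Rams, \emph{Hausdorff dimension in inhomogeneous Diophantine approximation}, Int. Math. Res. Not. (2021).

\bibitem{ET} M.~Einsiedler and J.~Tseng, \emph{Badly approximable systems of affine forms, fractals, and Schmidt games}, J. Reine Angew. Math. 660 (2011).

\bibitem{EM} A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem{Fal} K.~Falconer, \emph{Fractal geometry: mathematical foundations and applications}, 2nd ed., Wiley, 2003.

\bibitem{GG} O.~Gabber and Z.~Galil, \emph{Explicit constructions of linear-sized superconcentrators}, J. Comput. System Sci. 22 (1981).

\bibitem{Hen} D.~Hensley, \emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}, J. Number Theory 40 (1992).

\bibitem{Ito} S.~Ito, \emph{Some skew product transformations associated with continued fractions and their invariant measures}, Tokyo J. Math. 9 (1986).

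\bibitem{KKL} T.~Kim, W.~Kim and S.~Lim, \emph{Dimension estimates for badly approximable affine forms}, arXiv preprint, 2021.

\bibitem{Kle} D.~Kleinbock, \emph{Badly approximable systems of affine forms}, J. Number Theory 79 (1999).

\bibitem{LPTX} J.~Li, W.~Pan, Y.~Tong and D.~Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.

\bibitem{LSS} S.~Lim, N.~de Saxc\'e and U.~Shapira, \emph{Dimension bound for badly approximable grids}, arXiv:1706.09600.

\bibitem{Mat} P.~Mattila, \emph{Fourier analysis and Hausdorff dimension}, Cambridge University Press, 2015.

\bibitem{Mor} C.~G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018).

\bibitem{MY} C.~G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).

\bibitem{PS} Y.~Peres and W.~Schlag, \emph{Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc. 42 (2010).

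\bibitem{Ros} M.~Rosenfeld, \emph{Another approach to non-repetitive colorings of graphs of bounded degree}, Electron. J. Combin. 27 (2020).

\bibitem{Shm} P.~Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).

\bibitem{Wu} M.~Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019).

\end{thebibliography}

\end{document}
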